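\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\A}{\mathbb A}\newcommand{\PP}{\mathbb P}\newcommand{\F}{\mathbb F}
\newcommand{\Gm}{\mathbb G_m}\newcommand{\OF}{\mathfrak o}\newcommand{\p}{\mathfrak p}
\newcommand{\cE}{\mathcal E}\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}\newcommand{\cL}{\mathcal L}
\newcommand{\GL}{\mathrm{GL}}\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Nm}{\operatorname{Nm}}\newcommand{\dd}{\mathrm d}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[The true size of newforms of prime power level]{The true size of newforms of prime power level on $\GL(2)$ over $\F_q(t)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

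\begin{abstract}
Let $\phi$ be an $L^2$-normalized cuspidal newform on $\GL_2$ over $\F_q(t)$. Suppose that its level, of norm $N$, is a power of a place of degree one, and that the conductor of its central character has norm less than $N^{1/2}$. In characteristic at least $17$ we prove that $\|\phi\|_\infty\ll_q N^{1/12+O(1/\log q)}$, and we show that the exponent $1/12$ is attained. This is the exponent predicted by the local Whittaker newform. When the level is an odd power, we prove the bound $N^{O(1/\log q)}$, which establishes for large $q$ the analogue of a conjecture of Saha.
\end{abstract}
\maketitle

\section{Introduction}

Let $f$ be a classical newform of level $N$ and fixed archimedean type, whose character has conductor $M$. All $L^2$-norms in this paper refer to probability measures. Templier \cite{Te} discovered that $\|f\|_\infty/\|f\|_2$ can be as large as $N^{1/4-\eps}$ when $M=N$. Saha \cite{Sa1} found large values for a wider range of characters. He proposed that peaks of local Whittaker newforms are the only source of large values, and conjectured the bound $N^\eps$ when the character is not highly ramified.

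Assing \cite{As} then showed that the local Whittaker newform can reach the size $N^{1/12}$ even for $M=1$. If Saha's principle is right, the correct general bound at prime power level with $M<N^{1/2}$ is therefore
\begin{equation}\label{conj}
\|f\|_\infty/\|f\|_2\ll_\eps N^{1/12+\eps}.
\end{equation}
This is the depth aspect counterpart of the bound $\lambda^{1/12+\eps}$ expected for Maass forms on the modular surface; see \cite{IS,Sar}. The following upper bounds are the natural points of comparison.
\begin{itemize}
\item $N^{1/4+\eps}$ for powers of a fixed prime and $M\le N^{1/2}$, due to Saha \cite{Sa2}.
\item $N^{5/24+\eps}$ in the depth aspect on compact arithmetic surfaces, due to Hu and Saha \cite{HS}.
\item $N^{1/4+O(1/\log q)}$ for squarefree level over $\F_q(t)$, due to Sawin \cite{Saw}.
\end{itemize}

We prove the analogue of \eqref{conj} over $\F_q(t)$ for large $q$. Let $q$ be a power of an odd prime $p$. Let $\pi$ be a unitary cuspidal representation of $\GL_2$ over $\F_q(t)$, ramified only at one place of degree one, which we take to be $\infty$. Let $N=q^n$ and $q^m$ be the norms of the conductors of $\pi$ and of its central character. Let $\phi\in\pi$ be the newform.

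\medskip
\noindent\textbf{Theorem A.} \emph{There is an absolute constant $c$ such that, with $\eps_q=c/\log q$, the following hold whenever $m<n/2$.}
\begin{enumerate}
\item \emph{If $p\ge17$, then $\|\phi\|_\infty/\|\phi\|_2\ll_q N^{1/12+\eps_q}$.}
\item \emph{Let $n$ be even. Suppose that $\pi_\infty$ is a principal series and $q\equiv1\pmod 4$, or that $\pi_\infty$ is supercuspidal and $q\equiv3\pmod 4$. Then $\|\phi\|_\infty/\|\phi\|_2\gg_q N^{1/12-\eps_q}$.}
\item \emph{If $n$ is odd, then $\|\phi\|_\infty/\|\phi\|_2\ll_q N^{\eps_q}$.}
\item \emph{We have $|\phi(g)|/\|\phi\|_2\ll_q N^{\eps_q}q^{h(g)/2}$, where $h(g)$ is the height of $g$ in the cusp, defined in \S\ref{s:globalnot}.}
\end{enumerate}
\medskip

For $p\ge17$, forms as in (2) exist for infinitely many $n$; see Remark~\ref{r:airy}. Parts (1) and (2) determine the sup-norm of every such form:
\[
\|\phi\|_\infty/\|\phi\|_2=N^{1/12+O(1/\log q)}\qquad(n\to\infty).
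\]
Part (2) is Assing's phenomenon, transported to positive characteristic. The main work lies in (1).

\begin{remark}
The upper bounds have content only when $q$ is large, although $q$ is fixed as $n\to\infty$. For even $n$ outside the cases of (2), one expects the exponent $0$, and we obtain only (1) and (4). We do not treat $m\ge n/2$, and we prove nothing over number fields.
\end{remark}

Our method is to write $\phi(g)$ as an exponential sum whose variables are the coefficients of the Fourier index together with those of an integral for the local Whittaker newform. We give the $l$-th coefficient the weight $l$. The wild ramification of the Galois representation then becomes part of a weighted homogeneous leading form. The loss against square-root cancellation is bounded by the dimension of the critical locus of this form. That locus is governed by a polynomial equation, for which we prove the following.

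\medskip
\noindent\textbf{Theorem B.} (Proposition~\ref{p:dim}.) \emph{Let $p\ge17$, $d\ge0$, $e\ge1$ and $\rho=d+e$. The variety of triples of polynomials $(M,b,H)$ in $\overline{\F}_p[T]$ with}
\[
b^2-1=M(b+H),\quad M\ne0,\quad \deg M\le d,\quad \deg b<\rho,\quad T^\rho\mid H,\quad\deg H\le\rho+e
\]
\emph{has dimension at most $\max(\rho/3,e/2)+1$.}
\medskip

The use of a leading form goes back to Deligne \cite[Th.~8.4]{De1}, and to Katz \cite{Ka3} in the singular case. Sawin \cite{Saw} introduced $\ell$-adic methods into the sup-norm problem, working with polar multiplicities. Our Betti number estimate combines his formula for characteristic cycles with the method of Wan and Zhang \cite{WZ}. The proof of Theorem B is modelled on Jarn\'ik's bound for lattice points on convex curves \cite{Ja}.

\section{The local Whittaker newform}\label{s:local}

This section adapts to characteristic $p$ what we need from \cite{Sa1} and \cite{As}.

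\subsection{Some notations}
Put $T=1/t$, $F_\infty=\F_q((T))$, $\OF=\F_q[[T]]$ and $\p=T\OF$. Let $v$ be the valuation, and let $[T^j]x$ be the coefficient of $T^j$ in $x$. Fix a nontrivial character $\psi_0$ of $\F_q$ and put $\psi(x)=\psi_0([T^{-1}]x)$. Unit groups have volume one. We write
\[
a(y)=\begin{pmatrix}y&\\&1\end{pmatrix},\qquad n(x)=\begin{pmatrix}1&x\\&1\end{pmatrix},\qquad w=\begin{pmatrix}&1\\-1&\end{pmatrix}.
\]
The letter $C$ denotes an absolute constant, not always the same.

For bounded $n$ there are finitely many $\pi$ up to unramified twist. So we assume $n\ge4$, and put $r=\lfloor n/2\rfloor$. The representation $\pi_\infty$ is tempered \cite{La}. Let $\omega$ be its central character. As $p$ is odd and $m<n/2$, the representation $\pi_\infty$ is attached to a unitary character $\xi$ of a quadratic \'etale algebra $L/F_\infty$, of one of the following types.
\begin{enumerate}
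\item[(a)] $n=2r$, $L$ is split, and $\xi=(\chi_1,\chi_2)$, with both conductor exponents equal to $r$.
\item[(b)] $n=2r$, $L$ is an unramified field extension, and $\xi$ has conductor exponent $r$.
\item[(c)] $n=2r+1$, $L=F_\infty(\tau)$ with $\tau^2\in\F_q^\times T$, and $\xi$ has conductor exponent $2r$.
\end{enumerate}
Indeed, the other principal series, the twists of the Steinberg representation, and the representations with $L$ ramified and $n$ even all have $m\ge n/2$.

Let $W$ be the vector in the $\psi$-Whittaker model of $\pi_\infty$ that satisfies $W(1)=1$ and is fixed by the matrices in $\GL_2(\OF)$ with bottom row $(0,1)$ modulo $\p^n$. Since $L(s,\pi_\infty)=1$, the function $W(a(y))$ is the characteristic function of $\OF^\times$.

In cases (a) and (b), put $l_0=\lceil r/3\rceil$. There is $\beta\in\OF_L^\times$ such that
\[
\xi(1+X+X^2/2)=\psi(T^{-r}\Tr(\beta X))\qquad(X\in T^{l_0}\OF_L).
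\]
The hypothesis $m<r$ gives $\Tr\beta\in\p$.

\subsection{An integral formula}
\begin{lemma}\label{l:int}
Let $x\in\p^{-r}$ and $v(y)=i-n$. Then $W(a(y)wn(x))$ vanishes unless $i\ge0$ in case \textup{(a)}, or $i=0$ in cases \textup{(b)}, \textup{(c)}. In these cases it equals
\[
|y|^{1/2}\omega(y)\sum_\delta c_\delta\int_{\OF_L^\times}\xi^{-1}(Y)\,\psi\bigl(\Tr(\delta Y)+xy^{-1}\Nm(\delta Y)\bigr)\,d^\times Y,
\]
with constants $|c_\delta|\asymp_q1$. Here $\delta\in\{(T^{i-r},T^{-r}),(T^{-r},T^{i-r})\}$ in case \textup{(a)}, $\delta=T^{-r}$ in case \textup{(b)}, and $\delta=\tau^{-n}$ in case \textup{(c)}.
\end{lemma}
\begin{proof}
Let $\mu$ be a unitary character and $\Re s<0$. The local functional equation \cite[Th.~2.18]{JL} reads
\[
\int W(a(y)wn(x))(\mu\omega)^{-1}(y)|y|^{\frac12-s}d^\times y=\gamma(s,\mu\pi_\infty)\int_{\OF^\times}\psi(xu)\mu(u)\,d^\times u.
\]
Up to a constant of modulus one, $\gamma(s,\mu\pi_\infty)$ is the Tate factor of $\xi_\mu=\xi\cdot(\mu\circ\Nm)$ \cite[Th.~4.7]{JL}. For the self-dual measure, this factor is
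\[
\sum_{\delta\in L^\times/\OF_L^\times}\int_{\delta\OF_L^\times}\xi_\mu^{-1}(Y)\,|\Nm Y|^{-s}\psi(\Tr Y)\,dY.
\]
Mellin inversion gives the stated formula, with $\delta$ running over all classes such that $v(\Nm\delta)=v(y)$. Only characters $\mu$ of conductor exponent at most $r$ occur. In cases (b) and (c), $\xi_\mu$ then has the same conductor as $\xi$. In case (a), both $\mu\chi_j$ have conductor exponent at most $r$, with equality for at least one. The vanishing of Gauss sums leaves only the listed $\delta$.
\end{proof}

\subsection{The transition range}
Let $n=2r$. For $u\in\OF$ put
\begin{gather*}
I(u)=q^r\int_{\OF_L^\times}\xi^{-1}(Y)\psi\bigl(T^{-r}(\Tr Y+u\Nm Y)\bigr)d^\times Y,\\
\Delta(u)=(1+u\Tr\beta)^2-4u^2\Nm\beta.
\end{gather*}
Thus $|W(a(y)wn(x))|\asymp_q|I(T^{-r}x/y)|$ when $v(y)=-n$ and $x\in\p^{-r}$.

\begin{lemma}\label{l:airy}
We have $I(u)\ll_q\min(|\Delta(u)|^{-1/4},q^{r/6})$. Under the hypothesis of Theorem \textup{A(2)}, $\max_u|I(u)|\gg_q q^{r/6}$.
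\end{lemma}
\begin{proof}
Split $\OF_L^\times$ into cosets of $1+T^{l_0}\OF_L$. On one of them write $Y=Y_0(1+X+X^2/2)$, and put $b=u\Nm Y_0$. Up to a constant, the integrand is
\[
\psi\Bigl(T^{-r}\bigl(\Tr((Y_0+b-\beta)X)+\tfrac12Q(X)\bigr)\Bigr),\qquad Q(X)=\Tr(Y_0X^2)+b(\Tr X)^2.
\]
This Gauss integral vanishes unless $Y_0$ can be chosen in the coset with $Y_0\equiv\beta-b\pmod{T^{r-l_0}}$. In that case
\[
u\Nm(\beta-b)\equiv b\pmod{T^{r-l_0}}.
\]
Since $r-l_0\ge2l_0-2$, this quadratic congruence leaves $O_q(1)$ cosets.

For these cosets $Q$ is nonzero modulo $T$. Its determinant is a unit times $1+u\Tr Y_0$, and $(1+u\Tr Y_0)^2\equiv\Delta(u)\pmod{T^{r-l_0}}$. So each of them contributes to $I(u)$ a term of modulus $\asymp_q\min(|\Delta(u)|^{-1/4},q^{r/2-l_0})$. This proves the upper bound.

As $\Tr\beta\in\p$, the hypothesis of Theorem A(2) says exactly that $\Nm\beta$ is a square, say $b_0^2$. Take $Y_0=\beta-b_0$, which is a unit, and $u_0=b_0/\Nm Y_0$. Then $\Delta(u_0)=0$. Average $I(u)\psi(-T^{-r}(u-u_0)\Nm Y_0)$ over $u\in u_0+\p^{r-l_0}$. The result is the integral defining $I(u_0)$, restricted to $\Nm Y\equiv\Nm Y_0\pmod{T^{l_0}}$. The only coset that contributes is that of $Y_0$, and it contributes a term of modulus $\asymp_q q^{r/6}$.
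\end{proof}

\section{Bounds for the exponential sums}

\subsection{Some notations}\label{s:sheaves}
After an unramified twist, the central character of $\pi$ has finite order. For monic $f\in\F_q[t]$, let $\lambda(f)$ be the Hecke eigenvalue, so that $L(s,\pi)=\sum\lambda(f)|f|^{-s}$. Fix $\ell\ne p$ and $\overline{\mathbb Q}_\ell\simeq\mathbb C$. By the Langlands correspondence of Drinfeld and Lafforgue \cite{La}, $\pi$ corresponds, compatibly at all places, to an irreducible lisse sheaf $\cE$ of rank two on $\A^1$, pure of weight zero.

We identify a monic $f$ of degree $d$ with $\nu=T^df$. This is a polynomial in $T$ of degree at most $d$ with $\nu(0)=1$. Such polynomials form the space $\A^d=\mathrm{Sym}^d\A^1\subset\PP^d$. For a sheaf $\cG$ on $\A^1$, let $\cG^{(d)}$ be the $S_d$-invariant part of the direct image of $\cG^{\boxtimes d}$ on this space. The trace function of $\cE^{(d)}$ is $\lambda$.

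A character $\chi$ of a group of principal units defines, by the Lang isogeny, a multiplicative rank one sheaf $\cL_\chi$ on the corresponding unipotent group. The Hecke character $f\mapsto\chi^{-1}(\nu)$ has component $\chi$ on $1+\p$, and its sheaf on $\A^1$ is $x\mapsto\cL_\chi^{-1}(1-xT)$. Compatibility at $\infty$ therefore gives the following descriptions over $\overline{\F}_q$.
\begin{itemize}
\item In cases (a) and (b), $L$ splits over $\F_{q^2}$ and $\xi$ becomes a pair $(\chi_1,\chi_2)$. Inertia at $\infty$ acts on $\cE$ by two characters of finite order. Up to tame characters they are those of $\cL_{\chi_j}^{-1}(1-xT)$.
\item In case (c) we rescale so that $\tau^2=T$. The same then holds for the pullback of $\cE$ by $x=X^2$, with the sheaves $\cL_\xi^{-1}(1\pm X\tau)$.
\end{itemize}
All cohomology is taken over $\overline{\F}_q$.

\subsection{The main estimate}
Fix $0\le i\le d\le n-r-2$, with $i=0$ in cases (b) and (c). Let $\delta$ be as in Lemma~\ref{l:int}. By symmetry we take $\delta=(T^{i-r},T^{-r})$ in case (a). For $u\in\OF$ and an affine linear form $\alpha$ on $\A^{d-i}$, put
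\begin{equation}\label{e:S}
S=\sum_{\nu\in\A^{d-i}(\F_q)}\sum_Y\lambda(\nu)\,\omega(\nu)\,\xi^{-1}(Y)\,\psi\Bigl(\Tr(\delta Y)+\frac{u\Nm Y}{T^r\nu}\Bigr)\psi_0(\alpha(\nu)).
\end{equation}
Here $Y$ runs over the units of $\OF_L/T^r\OF_L$ with a prescribed constant term. So $(\nu,Y)$ runs over an affine space $Z$ of dimension $k=d-i+n-2$. For even $n$ we put
\[
\rho=r-1,\qquad e=\rho-d\ge1.
\]

\begin{theorem}\label{t:S}
We have $|S|\le C^nq^{(k+D)/2}$, where we may take
\begin{enumerate}
\item $D=1$ if $n$ is odd;
\item $D=i+e+4$ if $n$ is even;
\item $D=i+\rho/3+3$ if $n$ is even, $p\ge17$, and either $i>0$ or $e\le2\rho/3$.
\end{enumerate}
\end{theorem}

Up to a constant of modulus one, the summand in \eqref{e:S} is the trace function of a sheaf $\cF$ on $Z$ of weight zero. By the trace formula and Deligne's theorem \cite{De2}, it suffices to prove that
\begin{gather}
\sum_j\dim H^j_c(Z,\cF)\le C^n,\label{e:betti}\\
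H^j_c(Z,\cF)=0\quad\text{for }j>k+D.\label{e:van}
\end{gather}

For even $n$ we use other coordinates. Write $Y=(Y_1,Y_2)$, replace $Y_1$ by $\nu Y_1$, and put $M=T^i\nu$ and $\cE'=\cE\otimes\cL_{\chi_2}(1-xT)$. Then $\cF$ becomes
\begin{equation}\label{e:F}
\cE'^{(d-i)}(\nu)\otimes\cL_{\chi_1}^{-1}(Y_1)\otimes\cL_{\chi_2}^{-1}(Y_2)\otimes\cL_{\psi_0}\bigl([T^\rho](MY_1+Y_2+uY_1Y_2)+\alpha(\nu)\bigr).
\end{equation}
Up to tame characters, $\cE'$ has the monodromy of $\cL_\chi(1-xT)\oplus1$ at $\infty$, where $\chi=\chi_2/\chi_1$. From now on $\beta\in\overline{\F}_q^\times$ denotes the constant term of the first component of the earlier $\beta$. On the line $1+sT^\rho$, the sheaves $\cL_{\chi_1}$, $\cL_{\chi_2}$, $\cL_\chi$ are then $\cL_{\psi_0}(\beta s)$, $\cL_{\psi_0}(-\beta s)$, $\cL_{\psi_0}(-2\beta s)$.

\subsection{Some useful facts}

\subsubsection*{The local structure of symmetric powers}
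Let $\cG$ be lisse of rank two on $\A^1$, with inertia at $\infty$ acting by a sum of two characters of finite order. Their wild parts extend to rank one lisse sheaves $\cL_1,\cL_2$ on $\A^1$. Given a divisor in $\PP^d$, choose $t_0\in\A^1$ outside its support. There are Kummer sheaves $\mathcal K_j$ such that $\cG\simeq\bigoplus_j\cL_j\otimes\mathcal K_j(t-t_0)$ over the strict henselization at each point of the support. Hence, over the strict henselization of $\PP^d$ at the divisor,
\begin{equation}\label{e:loc}
\cG^{(d)}\simeq\bigoplus_{d_1+d_2=d}\mathrm{mult}_*\Bigl(\boxtimes_{j=1,2}\ \cL_j^{(d_j)}(f_j)\otimes\mathcal K_j(f_j(t_0))\Bigr),
\end{equation}
where $\mathrm{mult}(f_1,f_2)=f_1f_2$ and all sheaves are extended by zero.

\subsubsection*{Weighted compactifications}
The vanishing of a direct image under an open immersion into a weighted projective space, or into its product with a variety, may be tested on the punctured affine cone. Indeed, let $x$ be a coordinate of weight $a$. The chart $x\ne0$ is the quotient of the slice $\{x=1\}$ by $\mu_a$, so any sheaf on it is a summand of the direct image of its pullback to the slice. Moreover $\Gm\times\{x=1\}$ is a $\mu_a$-torsor over the part $x\neq0$ of the cone, and so is \'etale over it up to a universal homeomorphism.

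\begin{lemma}\label{l:artin}
Let $\Gm$ act on $Z=\A^k$ with positive weights, and let $\cF$ be a constructible sheaf on $Z$. Pull $\cF$ back to $\Gm\times Z$ by $(\sigma,\bar z)\mapsto\sigma^{-1}\cdot\bar z$, and let $\cF^*$ be the derived direct image on $\A^1\times Z$. Suppose that $\cF^*$ vanishes on $\{0\}\times(Z\smallsetminus\Sigma)$, where $\Sigma\ni0$ is closed, $\Gm$-stable and of dimension at most $D$. Then \eqref{e:van} holds.
\end{lemma}
\begin{proof}
Let $\iota$ be the inclusion of $Z$ in $\overline Z=(\A^1\times Z\smallsetminus0)/\Gm$. The complex $K=\cF[k]$ lies in ${}^pD^{\le0}$. By Artin's theorem \cite[4.1.1]{BBD}, $H^j(Z,K)=0$ for $j>0$, and $R\iota_*K\in{}^pD^{\le0}$. The restriction of $R\iota_*K$ to $\overline Z\smallsetminus Z$ also lies in ${}^pD^{\le0}$, and its support has dimension at most $D-1$. So its cohomology vanishes in degrees greater than $D-1$. Now use the long exact sequence relating it to $H_c^*(Z,K)$ and $H^*(Z,K)$.
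\end{proof}

\subsubsection*{Small translations}
\begin{lemma}\label{l:clean}
Let $a\colon\A^1\times X\to X$ be an action of the additive group. Let $\iota\colon U\to X$ be a stable open subset, $\cG$ a sheaf on $U$, and $x\notin U$ a fixed point. Let $\mathcal M$ be lisse of rank one on a neighbourhood of $\A^1\times\{x\}$, and non-constant on $\A^1\times\{x\}$. If $a^*\cG\simeq\mathrm{pr}^*\cG\otimes\mathcal M$ where both sides are defined, then $(R\iota_*\cG)_x=0$.
\end{lemma}
\begin{proof}
Smooth base change and the projection formula give $a^*R\iota_*\cG\simeq\mathrm{pr}^*R\iota_*\cG\otimes\mathcal M$. On $\A^1\times\{x\}$ both pullbacks are constant with stalk $(R\iota_*\cG)_x$, while $\mathcal M$ is not constant.
\end{proof}

We call $\mathcal M$ the \emph{multiplier}. We will compute it as follows. Let $G$ be a polynomial in $T$ with fixed nonzero constant term. Give its coefficient $G_l$ the weight $l$, so that $\bar G(T)=G(\sigma T)$. For $1\le l\le\rho$, consider the translation
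\begin{equation}\label{e:tr}
G\mapsto G+s\sigma^{\rho-l}T^l,\qquad\text{that is,}\qquad\bar G\mapsto\bar G+s\sigma^\rho T^l.
\end{equation}
Modulo $T^{\rho+1}$, it multiplies $G$ by
\[
1+s\sum_{l\le j\le\rho}\sigma^{\rho-j}\bigl([T^{j-l}]\bar G^{-1}\bigr)T^j,
\]
whose coefficients are regular at $\sigma=0$. Let $\cL$ be a multiplicative sheaf on principal units modulo $T^{\rho+1}$, equal to $\cL_{\psi_0}(cs)$ on $1+sT^\rho$. Then $\cL(G)$ has a lisse multiplier, and on $\sigma=0$ it equals $\cL_{\psi_0}(cs[T^{\rho-l}]\bar G^{-1})$.

Similarly, let $\Phi$ be a polynomial of weighted degree at most $\rho$, with part $\Phi_\rho$ in degree $\rho$. Then $\cL_{\psi_0}(\Phi)$ has a lisse multiplier, and on $\sigma=0$ it equals $\cL_{\psi_0}(s\,\partial\Phi_\rho/\partial G_l)$, evaluated at the barred variables.

\subsection{The Betti numbers}
\begin{proposition}\label{p:betti}
Let $\cG_1,\dots,\cG_J$ be lisse of rank at most two on $\A^1$. Suppose that inertia at $\infty$ acts on each by a sum of characters of finite order and Swan conductor at most $n$. Let $d_j\le n$ and $\cG=\boxtimes_j\cG_j^{(d_j)}$. Let $X\subset\prod\A^{d_j}$ have pure codimension $c$ and be defined by $c$ equations of degree at most two in each of the $J$ groups of variables. Then $\sum_j\dim H^j_c(X,\cG)\le C_J^n$, with $C_J$ depending only on $J$.
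\end{proposition}
\begin{proof}
Put $g=\sum d_j$. Let $B_c$ be the supremum of $\dim H_c^{g-c}(X,\cG)$ over such $X$. The sheaf $\cG$ is a summand of the direct image of a lisse sheaf under a finite map $\A^g\to\A^g$. Hence $\cG|_X[g-c]$ is perverse. By Deligne's weak Lefschetz theorem \cite[Appendix]{Ka2}, the Gysin map from a general hyperplane section is surjective onto $H_c^j(X,\cG)$ for $j>g-c$. So $\dim H_c^{g-c+j}(X,\cG)\le B_{c+j}$ for $j\ge0$. The lower groups vanish by Artin's theorem.

Next let $f\colon\mathcal X\to\mathcal S$ be the universal family over the affine space of all systems of $c$ equations. The space $\mathcal X$ is a vector bundle over $\A^g$ and $f$ is affine, so $Rf_!\cG[\dim\mathcal X]\in{}^pD^{\ge0}$. Therefore $R^{g-c}f_!\cG$ has no local sections supported on proper closed subsets, and its stalks inject into its generic stalk. This is the specialization argument of \cite{WZ}. It shows that $B_c$ is attained by a general member $X_c$, whence
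\[
B_c\le|\chi_c(X_c,\cG)|+\sum_{j>0}B_{c+j}.
\]
The total Betti number is thus at most $2^{g+1}\max_c|\chi_c(X_c,\cG)|$. It remains to bound these Euler characteristics.

Suppose first that all $\cG_j$ have rank one, and put $a_j=1+\mathrm{Sw}_\infty\cG_j$. By \cite[\S2]{Saw}, the extension by zero of $\cG_j^{(d_j)}[d_j]$ has characteristic cycle $\sum_i\binom{a_j}{i}[T^*_{\PP^{d_j-i}}\PP^{d_j}]$. Characteristic cycles commute with external products and properly transversal pullback, and they determine Euler characteristics \cite{Sai1,Sai2}. So $\chi_c(X_c,\cG)$ is a signed sum of at most $2^{J(n+1)}$ Euler characteristics of smooth complete intersections of type $(2,\dots,2)$ in products $\prod\PP^{d'_j}$ with $d_j'\le d_j$. Each of these is the coefficient of $\prod z_j^{d'_j}$ in
\[
\prod_j(1+z_j)^{d'_j+1}\Bigl(\frac{2\sum z_j}{1+2\sum z_j}\Bigr)^c.
\]
Cauchy's inequality on $|z_j|=1/(4J)$ gives the required bound.

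In general, replace each $\cG_j$ of rank two by $\cL_1\oplus\cL_2$, as in \eqref{e:loc}. This does not change $\chi_c(X,\cG)$. Indeed, the Euler characteristic of a lisse sheaf on a normal variety depends only on its rank and its restrictions to the pro-$p$ subgroups of the inertia groups of a normal compactification \cite{Il,Vi}. Apply this to the strata of a fine enough stratification of $X$, compactified over $\prod\PP^{d_j}$. By Mackey's formula, the Kummer factors in \eqref{e:loc} do not affect these restrictions.

After the replacement, $\chi_c$ is a sum of at most $(n+1)^J$ Euler characteristics on preimages of $X$ under multiplication maps. The rank one case applies to them, with at most $2J$ groups of variables.
\end{proof}

We deduce \eqref{e:betti}. A multiplicative sheaf on principal units modulo $T^{\rho+1}$ is of the form $\cL^{(\rho)}$, where $\cL$ is its pullback by $x\mapsto1-xT$. We treat a factor $\cL_{\psi_0}(\Phi)$ by adding one variable $s$, the sheaf $\cL_{\psi_0}(s)$, and the equation $s=\Phi$. For even $n$, Proposition~\ref{p:betti} now applies to \eqref{e:F}.

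For odd $n$, replace $Y$ by $\nu Y$ in \eqref{e:S}. This removes $\omega(\nu)$ and makes the additive phase linear in $\nu$ and at most quadratic in $Y$. Further, $\cE^{(d)}$ is a summand of the direct image of $\cE(X^2)^{(d)}$ under $A(\tau)\mapsto A(\tau)A(-\tau)$. So the proposition applies again.

\subsection{The case of odd $n$}
Give the coefficient of $\tau^l$ in $Y$ and in $\nu$ the weight $l$. We use the translations \eqref{e:tr} with $\tau$ in place of $T$ and $\rho'=2r-1$ in place of $\rho$. Write $\nu=\prod_{j\le d}(1-X_j^2T)$, with $X_j$ of weight one. This is a finite cover of $Z$. It suffices to prove the vanishing required by Lemma~\ref{l:artin} on this cover, with $\boxtimes_j\cE(X_j^2)$ in place of $\cE^{(d)}$. The factors of \eqref{e:S} involving $\omega$, $u$ and $\alpha$ have weight at most $2r-2<\rho'$. So their multipliers are trivial on $\sigma=0$.

Consider a point with $\sigma=0$ and some $\bar X_j\ne0$. Near it, $\cE(X_j^2)$ is the sum of the sheaves $\cL_\xi^{-1}(1\pm X_j\tau)$, each twisted by a Kummer sheaf in $X_j$. Translate $\bar X_j$ by $s\sigma^{\rho'}$. On $\sigma=0$ the Kummer sheaves have trivial multiplier. The two summands therefore have multipliers $\cL_{\psi_0}(\pm cs\bar X_j^{\rho'-1})$ with $c\ne0$. By Lemma~\ref{l:clean}, the stalk vanishes.

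The term $\Tr(\delta Y)$ contributes a multiple of $[\tau^{\rho'}]Y$ to the phase. So translating the coefficients of $Y$ shows that the stalk also vanishes unless $\bar Y^{-1}$ is constant modulo $\tau^{\rho'}$. Hence we may take for $\Sigma$ the line of the last coefficient of $Y$. This proves Theorem~\ref{t:S}(1).

\subsection{The case of even $n$}
In \eqref{e:F}, give the coefficient of $T^l$ in $M$, $Y_1$ and $Y_2$ the weight $l$. Note that the fixed term $T^i$ of $M$ becomes $\sigma^iT^i$ in $\bar M$. Put $u_0=u(0)$.

For $0\le d_1\le d-i$, consider polynomials $A,B$ with $A(0)=1$, $\deg A\le d_1$ and $\deg B\le d-d_1$. We require $B(0)=1$ if $i=0$, and $T^{i+1}\mid B$ if $i>0$. Let $\mathrm{Cr}(d_1)$ be the variety of $(A,B,Y_1,Y_2)$ satisfying
\begin{align}
ABY_1+u_0Y_1Y_2\equiv\beta,\qquad Y_2+u_0Y_1Y_2&\equiv-\beta&&\pmod{T^\rho},\label{c1}\\
[T^{\rho-l}](BY_1-2\beta/A)&=0&&(1\le l\le d_1),\label{c2}\\
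[T^{\rho-l}](AY_1)&=0&&(i<l\le d-d_1).\label{c3}
\end{align}

\begin{proposition}\label{p:crit}
The hypothesis of Lemma~\ref{l:artin} holds with $\Sigma$ the union of $\{0\}$ and the closures of the images of the $\mathrm{Cr}(d_1)$ under $(A,B,Y_1,Y_2)\mapsto(AB,Y_1,Y_2)$.
\end{proposition}
\begin{proof}
Embed $\Gm\times Z$ in $\A^1\times Z\times\PP^{d-i}$, using the unscaled polynomial $\nu$ as last coordinate. By proper base change, it suffices to show that the direct image under this embedding vanishes at each point above $(0,\bar z)$, for $\bar z\notin\Sigma$.

At such a point we may use \eqref{e:loc}. This replaces $\cE'^{(d-i)}$ by $\cL_\chi(A)$, times Kummer factors, on the space of factorizations
\[
M=AB,\qquad A\in\A^{d_1},\qquad T^{-i}B\in\A^{d_2},\qquad d_1+d_2=d-i.
\]
Since $\bar M=\bar A\bar B$ and $\bar A(0)=1$, Gauss's lemma shows that the coefficients of $\bar B$ are integral over those of $\bar M$. This can fail for $\bar A$ when $i>0$. So we compactify the space of $\bar A$ to a weighted projective space, with homogeneous coordinates $(\eta,\hat A)\ne(0,1)$ and $\hat A(T)=A(\sigma\eta T)$.

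Let $X$ be the product of affine and projective spaces with coordinates
\[
\sigma,\ \bar M,\ \bar Y_1,\ \bar Y_2,\ \bar B,\ [\eta:\hat A],\ [A]\in\PP^{d_1},\ [T^{-i}B]\in\PP^{d_2}.
\]
Our sheaf lives on a closed subvariety of $\{\sigma\eta\ne0\}\subset X$, whose closure is proper over $\A^1\times Z\times\PP^{d-i}$. It is thus enough to prove that its direct image on $X$ vanishes at the points of that closure above $(0,\bar z)$.

Suppose first that $\eta\ne0$, and normalize $\eta=1$. Apply the translations \eqref{e:tr} to the free coefficients of $Y_1,Y_2,A,B$, changing $\bar M$ accordingly. They extend to this chart and fix every point with $\sigma=0$. For the coordinates $[A]$ and $[T^{-i}B]$ this holds because $l\le d<\rho$. For the same reason, the Kummer factors and $\alpha$ have trivial multipliers on $\sigma=0$. So the multipliers at our point are $\cL_{\psi_0}(s[T^{\rho-l}]E)$, where $E$ is respectively
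\[
\bar M+u_0\bar Y_2-\beta/\bar Y_1,\qquad1+u_0\bar Y_1+\beta/\bar Y_2,\qquad\bar B\bar Y_1-2\beta/\bar A,\qquad\bar A\bar Y_1.
\]
Since $\bar z\notin\Sigma$, one of these multipliers is non-constant, and Lemma~\ref{l:clean} applies.

Now suppose that $\eta=0$. We work on the cone with coordinates $(\eta,\hat A)$. For $1\le l\le d_1$, translate $A$ by $s(\sigma\eta)^{\rho-l}T^l$. This gives
\[
\hat A\mapsto\hat A+s(\sigma\eta)^\rho T^l,\qquad\bar M\mapsto\bar M+s\sigma^\rho\eta^{\rho-l}T^l\bar B,
\]
so the action again extends and fixes our point. The additive phase changes by a regular function divisible by $\eta^{\rho-l}$. The multiplier at our point is therefore $\cL_{\psi_0}(-2\beta s[T^{\rho-l}]\hat A^{-1})$. If all these were constant, then $d_1$ consecutive coefficients of $1/\hat A$ would vanish. By their linear recurrence, all later ones would vanish too, forcing $\hat A=1$. This is excluded, so Lemma~\ref{l:clean} applies here as well.
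\end{proof}

\subsection{The dimension of the critical locus}
Let $\mathcal C$ be the variety in Theorem B, now for any odd $p$.

\begin{proposition}\label{p:dim}
Let $X\subset\mathcal C$ be irreducible of dimension $D$. Then $D\le e+2$. If $p\ge17$, then $D\le\max(\rho/3,e/2)+1$. If moreover $M(0)=0$ on $X$, then $D\le\rho/3+1$.
\end{proposition}
\begin{proof}
Put $R=b+H$ and $U=2b-M$. The equation $b^2-1=MR$ gives
\begin{equation}\label{e:two}
R(b-H-M)=1-H^2,\qquad U^2=M^2+4MH+4.
\end{equation}
By the first identity, $R(0)\ne0$, and $H$ determines $R$ up to a scalar and finitely many choices. Since $H$ and $R$ determine $b$ and $M$, we get $D\le e+2$.

Now let $p\ge17$ and $D>0$. Regard $M,b,H$ as polynomials over the function field $\mathbb K$ of $X$. The derivations $\partial$ of $\mathbb K/\overline{\F}_p$ form a $\mathbb K$-space of dimension $D$. Extend them to $\mathbb K(T)$ by $\partial T=0$, and let $\dd$ be the corresponding exterior derivative. The map $\partial\mapsto(\partial M,\partial b,\partial H)$ is injective. A derivation does not raise degrees in $T$, and does not lower the order $v$ at $T=0$.

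\emph{Step 1: the forms $\dd M,\dd b,\dd H$ are proportional over $\mathbb K(T)$.} Each vector $(\partial M,\partial b,\partial R)$ is orthogonal to $(R,-2b,M)$, whose entries are coprime. So the cross product of two such vectors is $c\,(R,-2b,M)$ with $c\in\mathbb K[T]$. Its first entry is
\[
cR=\partial b\,\partial'R-\partial'b\,\partial R=\partial b\,\partial'H-\partial'b\,\partial H.
\]
The middle expression gives $\deg c\le\deg b<\rho$. The last gives $T^\rho\mid c$. Hence $c=0$.

\emph{Step 2: the case $\dd M=0$.} By \eqref{e:two}, $U\partial U=2M\partial H$, and $U$ is coprime to $M$. So $\partial U=MG$ and $2\partial H=UG$ for a polynomial $G$, and $\partial\mapsto G$ is linear and injective. In particular $U\ne0$. For $\partial\ne0$ we have $\deg G\le\deg U<\rho$ and $T^\rho\mid UG$. Thus $U(0)=0$, and so $M(0)\ne0$. It follows that $v(G)=v(\partial U)\ge v(U)$, whence $v(G)\ge\rho/2$. Also $2\deg G\le\deg UG\le\rho+e$. Therefore $D\le e/2+1$. This case does not occur if $M(0)=0$.

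From now on $\dd M\ne0$. By Step 1 the map $\partial\mapsto\partial M$ is injective. So $\deg\partial M$ takes $D$ distinct values for $\partial\neq0$. Write $\dd H=\gamma\,\dd M$. Applying $\dd$ gives $\dd\gamma\wedge\dd M=0$, so $\dd\gamma=\mu\,\dd M$ for some $\mu\in\mathbb K(T)$.

\emph{Step 3: the case $\mu\ne0$.} For every $\partial\ne0$,
\[
\mu\,(\partial M)^3=\partial M\,\partial^2H-\partial H\,\partial^2M.
\]
This is a nonzero polynomial, divisible by $T^\rho$ and of degree at most $d+\rho+e=2\rho$. Hence $3(D-1)\le\rho$.

\emph{Step 4: the case $\mu=0$.} Put
\[
\kappa=H-\gamma M,\qquad\theta=1+4\gamma,\qquad V=\theta M+2\kappa,\qquad\Gamma=4(\kappa^2-\theta).
\]
Then $\dd\gamma=\dd\kappa=\dd\Gamma=0$. The functions $\gamma=\partial H/\partial M$ and $\kappa$ vanish at $T=0$, so $\theta$ and $\Gamma$ are nonzero. By \eqref{e:two},
\[
V^2-\theta U^2=\Gamma,\qquad\dd V=\theta\,\dd M,\qquad U\dd U=V\dd M.
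\]
In particular $UV\ne0$. For $\partial\ne0$ consider the nonzero rational function
\[
\Phi_\partial=\theta\Bigl(\frac{\partial M}U\Bigr)^2=\theta\Bigl(\frac{\partial U}V\Bigr)^2=\frac{\partial U}U\cdot\frac{\partial V}V.
\]
The last expression shows that $\Phi_\partial$ is regular at $T=\infty$. It also shows that the poles have order at most two, and occur only at monic irreducibles $\varpi$ with $\dd\varpi\ne0$. If $\gamma$ is regular at $\varpi$ and $\Gamma$ is a unit there, then $U$ or $V$ is a unit, and the first two expressions show that $\Phi_\partial$ is regular.

Let $\Pi$ be the product of the $\varpi$ with $\dd\varpi\ne0$ that are poles of $\gamma$ or zeros of $\Gamma$. If $\dd f=0$ and $\dd\varpi\ne0$, the polar part of $\dd f/f$ shows that $p$ divides the order of $f$ at $\varpi$. The poles of $\gamma$ in $\A^1$ have total degree at most $d$. The zeros of $\Gamma$ have total degree at most $4\rho$, since $\Gamma(\partial M)^2$ is a polynomial of degree at most $4\rho$. Thus $\deg\Pi\le5\rho/p$. For all $\partial\neq0$, the function $\Pi^2\Phi_\partial$ is a nonzero polynomial of degree at most $2\deg\Pi$. Hence $D-1\le5\rho/p\le\rho/3$.
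\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:S}\textup{(2)} and \textup{(3)}]
By Lemma~\ref{l:artin} and Proposition~\ref{p:crit}, we must bound $\dim\mathrm{Cr}(d_1)$. This variety is a weighted cone. Imposing \eqref{c3} also for $1\le l\le i$ adds $i$ homogeneous equations of positive weight, and so lowers its dimension by at most $i$. After this, there are polynomials $P,Q$ with $\deg P<\rho-d+d_1$ and $\deg Q<\rho-d_1$ such that
\[
AY_1\equiv P,\qquad BY_1-2\beta/A\equiv Q\pmod{T^\rho}.
\]
So $BP-AQ\equiv2\beta$. This is an equality, since all degrees are less than $\rho$. Put $b=BP-\beta=AQ+\beta$. By \eqref{c1}, $b\equiv-u_0Y_1Y_2$ and $Y_2\equiv b-\beta=AQ$. In particular $AQ\ne0$. We conclude that
\[
b^2-\beta^2=AB\cdot PQ,\qquad b\equiv-u_0PQ\pmod{T^\rho}.
\]
If $u_0=0$ or $B=0$, then $b$ is constant. It follows that $A,B,Y_1,Y_2$ are constant modulo $T^\rho$, so this locus has dimension at most $2$. Otherwise
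\[
\Bigl(-\frac{AB}{u_0\beta},\ \frac b\beta,\ -\frac{b+u_0PQ}\beta\Bigr)\in\mathcal C.
\]
This point determines $A$ up to finitely many choices, because $A\mid b-\beta$. It then determines $B,P,Q$, and $Y_1,Y_2$ modulo $T^\rho$. So the fibres have dimension at most $2$. If $i>0$, the first entry vanishes at $T=0$. Proposition~\ref{p:dim} now gives the stated values of $D$.
\end{proof}

\section{The global application}

\subsection{Some notations}\label{s:globalnot}
By strong approximation we regard $\phi$ as a function on $\GL_2(\F_q[t])\backslash\GL_2(F_\infty)$. We scale it so that its Whittaker expansion is
\begin{equation}\label{e:whit}
\phi(g)=\sum_{c\in\F_q^\times}\ \sum_{f\text{ monic}}\frac{\lambda(f)}{|f|^{1/2}}\,W(a(cfT^{-2})g).
\end{equation}
The Rankin--Selberg method gives $\|\phi\|_2^2\asymp_q L(1,\mathrm{ad}^0\cE)$, where the $L$-function is taken on $\A^1$. The group $H^1_c(\A^1,\mathrm{ad}^0\cE)$ has weights at most $1$, and has dimension $O(n)$ by the Grothendieck--Ogg--Shafarevich formula. The group $H^2_c$ is zero or a line with Frobenius eigenvalue $-q$. Hence
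\begin{equation}\label{e:norm}
C^{-n}\ll_q\|\phi\|_2\ll_q C^n.
\end{equation}
Note that $C^n=N^{\log C/\log q}$.

By reduction theory, modulo $\GL_2(\F_q[t])$ and the centre, every $g$ has the form $a(T^{-h})k_0\,a(T^r)$ with $k_0\in\GL_2(\OF)$ and a unique $h\ge0$. We define the height by $h(g)=h$.

\subsection{The proof of Theorem A}
\subsubsection*{The upper bounds}
If the lower left entry of $k_0$ is a unit, the Bruhat decomposition puts $g$, modulo the centre, in the form
\begin{equation}\label{e:g}
g=n(x_0)\,a(y_0T^{-h-r})\,w\,n(x),\qquad y_0\in\OF^\times,\quad x\in\p^{-r}.
\end{equation}
Otherwise $g\,w\,a(T^n)$ has this form, with $h+n-2r$ in place of $h$. Up to a twist by the central character, right translation by $wa(T^n)$ takes $\phi$ to a newform of the contragredient of $\pi$, which satisfies the same hypotheses. So we may assume \eqref{e:g}.

Put $d=n-r-2-h$. By Lemma~\ref{l:int}, only the $f$ of degree $d-i$ with $0\le i\le d$ contribute to \eqref{e:whit}. Fix $c$ and $i$, and split the local integral according to the constant term of $Y$. The contribution becomes a sum of $O_q(1)$ terms of size
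\[
\ll_q q^{-(d-i)/2}\,q^{(n-i)/2}\,q^{-(n-2)}\,|S|,
\]
with $S$ as in \eqref{e:S} and $u=T^rx/(cy_0)$. By Theorem~\ref{t:S}, this is
\begin{equation}\label{e:shell}
\ll_q C^nq^{(D-i)/2}.
\end{equation}
In view of \eqref{e:norm}, Theorem~\ref{t:S}(1) gives part (3) of Theorem A. For even $n$ we have $e=h+1$, so Theorem~\ref{t:S}(2) gives part (4).

We turn to part (1), with $n$ even. If $i>0$ or $e\le2\rho/3$, then \eqref{e:shell} is $\ll_qC^nq^{r/6}$ by Theorem~\ref{t:S}(3). There remains the case $i=0$, $d<\rho/3$. Here we use $|\lambda(f)|\le2^d$ and bound the contribution by
\[
\ll_q2^dq^{-d/2}\sum_{\nu\in\A^d(\F_q)}|I(u/\nu)|.
\]
Modulo $T$, the quadratic polynomial $\Delta$ has distinct nonzero roots. So for $j\ge1$ the condition $v(\Delta(u/\nu))\ge j$ confines $\nu$ to at most two classes modulo $T^j$. These contain $O_q(q^{d-j}+1)$ polynomials. Lemma~\ref{l:airy} therefore gives
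\[
\sum_\nu|I(u/\nu)|\ll_q\sum_{0\le j\le2r/3}q^{j/4}(q^{d-j}+1)\ll_q q^d+q^{r/6}.
\]
Since $d<r/3$, the contribution is $\ll_q2^dq^{r/6}$. As $q^{r/6}=N^{1/12}$, part (1) follows.

\subsubsection*{The lower bound}
Each value of $W$ is a Fourier coefficient of a function $x\mapsto\phi(n(x)g)$ on the compact group $F_\infty/\F_q[t]$. Hence $\|\phi\|_\infty\ge\sup|W|$. Part (2) follows from Lemma~\ref{l:airy} and \eqref{e:norm}. This completes the proof of Theorem A. \qed

\begin{remark}\label{r:airy}
Here are explicit forms with exponent $1/12$. Let $p\ge17$ and $p\nmid j$. Consider the sheaf on $\A^1$ with trace function
\[
t\longmapsto-q^{-1/2}\sum_{x\in\F_q}\psi_0(x^3+3t^{2j}x).
\]
It is a pullback of the Airy sheaf, whose geometric monodromy group is $\mathrm{SL}_2$ and whose slopes at $\infty$ equal $3/2$ \cite{Ka1}. So it corresponds to a cuspidal $\pi$ with $m=0$ and $n=6j+2$. By stationary phase, its local representation at $\infty$ is induced from the algebra of critical points $x^2+t^{2j}=0$. This algebra splits exactly when $q\equiv1\pmod4$. Hence $\pi$ satisfies the hypothesis of Theorem A(2).
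\end{remark}

\begin{thebibliography}{99}
\bibitem{As} E. Assing, \emph{On the size of $p$-adic Whittaker functions}, Trans. Amer. Math. Soc. 372 (2019).
\bibitem{BBD} A. Beilinson, J. Bernstein and P. Deligne, \emph{Faisceaux pervers}, Ast\'erisque 100 (1982).
\bibitem{De1} P. Deligne, \emph{La conjecture de Weil I}, Publ. Math. IH\'ES 43 (1974).
\bibitem{De2} P. Deligne, \emph{La conjecture de Weil II}, Publ. Math. IH\'ES 52 (1980).
\bibitem{HS} Y. Hu and A. Saha, \emph{Sup-norms of eigenfunctions in the level aspect for compact arithmetic surfaces, II}, Compos. Math. 156 (2020).
\bibitem{Il} L. Illusie, \emph{Th\'eorie de Brauer et caract\'eristique d'Euler--Poincar\'e, d'apr\`es Deligne}, Ast\'erisque 82--83 (1981).
\bibitem{IS} H. Iwaniec and P. Sarnak, \emph{$L^\infty$ norms of eigenfunctions of arithmetic surfaces}, Ann. of Math. 141 (1995).
\bibitem{JL} H. Jacquet and R. P. Langlands, \emph{Automorphic forms on $\GL(2)$}, Lecture Notes in Math. 114, Springer, 1970.
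\bibitem{Ja} V. Jarn\'ik, \emph{\"Uber die Gitterpunkte auf konvexen Kurven}, Math. Z. 24 (1926).
\bibitem{Ka1} N. Katz, \emph{On the monodromy groups attached to certain families of exponential sums}, Duke Math. J. 54 (1987).
\bibitem{Ka2} N. Katz, \emph{Affine cohomological transforms, perversity, and monodromy}, J. Amer. Math. Soc. 6 (1993).
\bibitem{Ka3} N. Katz, \emph{Estimates for ``singular'' exponential sums}, Int. Math. Res. Not. (1999).
\bibitem{La} L. Lafforgue, \emph{Chtoucas de Drinfeld et correspondance de Langlands}, Invent. Math. 147 (2002).
\bibitem{Sa1} A. Saha, \emph{Large values of newforms on $\GL(2)$ with highly ramified central character}, arXiv:1412.5570.
\bibitem{Sa2} A. Saha, \emph{Hybrid sup-norm bounds for Maass newforms of powerful level}, Algebra Number Theory 11 (2017).
\bibitem{Sai1} T. Saito, \emph{The characteristic cycle and the singular support of a constructible sheaf}, Invent. Math. 207 (2017).
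\bibitem{Sai2} T. Saito, \emph{Characteristic cycle of the external product of constructible sheaves}, Manuscripta Math. 154 (2017).
\bibitem{Sar} P. Sarnak, \emph{Letter to Morawetz}, 2004.
\bibitem{Saw} W. Sawin, \emph{A geometric approach to the sup-norm problem for automorphic forms: the case of newforms on $GL_2(\F_q(T))$ with squarefree level}, arXiv:1907.08098.
\bibitem{Te} N. Templier, \emph{Large values of modular forms}, Camb. J. Math. 2 (2014).
\bibitem{Vi} I. Vidal, \emph{Th\'eorie de Brauer et conducteur de Swan}, J. Algebraic Geom. 13 (2004).
\bibitem{WZ} D. Wan and D. Zhang, \emph{Betti number bounds for varieties and exponential sums}, arXiv:2501.12623.
\end{thebibliography}

\end{document}
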